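# Uniqueness of five-dimensional biaxisymmetric vacuum black holes and the nonexistence of black lenses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every asymptotically flat, stationary, five-dimensional vacuum black hole with two commuting rotational symmetries and a connected horizon is a Myers–Perry black hole or a Pomeransky–Sen'kov black ring. Nothing is assumed about the rod structure, and the horizon may be degenerate. In particular, this class contains no black lens. The proof integrates the harmonic map equation for the Gram matrix of Killing fields around the orbit space. This reduces the problem to an eigenvalue inequality in a finite-dimensional Lorentzian vector space.

## 1. Introduction

Consider smooth, asymptotically flat, five-dimensional vacuum black holes with symmetry $\mathbb R\times U(1)^2$ and a connected horizon. Two families are known: the Myers–Perry black holes [MP], and the Pomeransky–Sen'kov rings [PS], which include the Emparan–Reall rings [ER].

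Topology allows infinitely many other possibilities. The horizon may be a lens space, and the exterior may contain any number of two-cycles. These possibilities are recorded by the *rod structure*. The open problem is to decide which rod structures occur.

**Previous results.**

- A solution is determined by its rod structure, including the rod lengths, and its angular momenta. This is due to Hollands and Yazadjiev [HY1, HY2], and to Figueras and Lucietti [FL] for degenerate horizons.
- Khuri, Weinstein and Yamada [KWY] constructed solutions for very general rod structures, including lenses, but possibly with conical singularities.
- In the non-degenerate case, the two simplest rod structures give exactly the two known families. See Morisawa and Ida [MI], Morisawa, Tomizawa and Yasui [MTY], and Lucietti and Tomlinson [LT1].
- Static solutions are Schwarzschild–Tangherlini [GIS].
- For the simplest lens rod structure, the Chen–Teo solution [CT] is singular. Lucietti and Tomlinson [LT2] proved nonexistence for this rod structure in two singly spinning cases and gave numerical evidence for general spins. They asked whether more complicated rod structures are always conically singular.

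The existence of a vacuum black lens is still listed as open in [Mon]. We settle the problem for all rod structures with a connected horizon.

**Theorem 1.** *Consider an asymptotically flat, stationary, biaxisymmetric vacuum black hole in five dimensions, in the standard setting of Section 2. Suppose its horizon $H$ is connected; it may be degenerate. Up to signs and interchange of the two rotation planes, its sequence of rods is*
$$(0,1),\ H,\ (1,0)\qquad\text{or}\qquad (0,1),\ H,\ (0,1),\ (1,0).$$
*Its domain of outer communication is isometric to that of a Myers–Perry black hole in the first case, and of a Pomeransky–Sen'kov ring in the second.*

The main new content is the exclusion of all other rod structures. Connectedness is necessary, as black Saturn shows [EF]. We do not treat solutions with only one rotational symmetry.

**Method.** Our formulation parallels the one that Kunduri and Lucietti [KL] used for toric instantons. They take the Gram matrix of Killing fields itself as the harmonic map, without twist potentials, and integrate its conserved current around the orbit space. They note that in Lorentzian signature the target is indefinite, so the Mazur argument fails. We show that enough positivity survives in the boundary data.

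To do so we add the spectral parameter of Belinski and Zakharov [BZ]. Integration of their linear system along the boundary was developed in [NM, LT1], and Section 3 rederives a form of the result of [LT1] suited to our purpose. The new argument is in Sections 4–6. For recent related work in four dimensions, see [HKWX] on black holes and [ADN, BKN] on instantons.

## 2. Setting

We work in the class of spacetimes of [HY1, HY2, FL, LT1]; see also [C, H]. Our standing hypotheses are its standard Weyl description, (W1)–(W4) below.

Let $\mathfrak k$ be the span of $\partial_t$ and the $2\pi$-periodic rotations $\eta_1,\eta_2$. Let $g$ be their $3\times3$ Gram matrix. With $*d\rho=dz$ and $*dz=-d\rho$, put
$$J=g^{-1}dg,\qquad \Theta=\tfrac12\rho*J .$$

**(W1) Weyl form.** Off the axes, the exterior metric is $g_{ab}dx^adx^b+e^{2\nu}(d\rho^2+dz^2)$ on the half-plane $\rho>0$. It satisfies $\det g=-\rho^2$ and $d\Theta=0$. The torus orbits are spacelike. The lapse $N=(-g^{tt})^{-1/2}$ is bounded, continuous and positive in the exterior, and tends to zero at the horizon.

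**(W2) Rods.** Junctions $z_1\le\dots\le z_n$ divide the boundary into rods $I_0,\dots,I_n$, where $I_j$ runs from $z_j$ to $z_{j+1}$ and $z_0=-\infty$, $z_{n+1}=\infty$. In the interior of $I_j$, the kernel of $g$ is spanned by a constant vector $v_j$.

One finite rod $I_h$ is the horizon, with $v_h=\partial_t+\Omega_1\eta_1+\Omega_2\eta_2$. We put $z_{h+1}=-z_h=\sigma\ge0$, and $\sigma=0$ means that the horizon is degenerate.

The other rods are axes. They have positive length, and their vectors are primitive in $\mathbb Z\eta_1+\mathbb Z\eta_2$, with $v_0=\eta_2$ and $v_n=\eta_1$. We call $j$ a *left corner* if $1\le j<h$, and a *right corner* if $h+1<j\le n$. At a corner, $\det(v_{j-1},v_j)=\pm1$.

**(W3) Smoothness.** The orbit space is a manifold with corners whose edges are the rods, and $g,z,\Theta$ are smooth on it. (The entries of $2\Theta$ are twist one-forms of the Killing fields.) Its boundary charts are:

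- $(\rho^2,z)$ at interior points of a rod of positive length;
- $\xi_\pm=r_j\pm(z-z_j)$, where $r_j^2=\rho^2+(z-z_j)^2$, at a junction that is not an end of a degenerate horizon;
- $(r,x)$, where $r^2=\rho^2+z^2$ and $x=z/r$, at a degenerate horizon. The horizon is then the edge $r=0$, and $g(v_h,v_h)=O(r^2)$.

On a rod of positive length set $c_j=\partial_{\rho^2}\,g(v_j,v_j)$. There are no conical singularities: $e^{2\nu}=c_j$ on each axis rod. Also $r_je^{2\nu}$ is continuous at each corner.

**(W4) Asymptotic flatness.** Here put $\xi_\pm=r\pm z$, and write $f=O_1(r^{-a})$ if $|f|+\rho|df|\le Cr^{-a}$. For some $\epsilon\in(0,1]$, as $r\to\infty$,
$$g_{tt}=-1+O_1(r^{-\epsilon}),\quad g_{11}=\xi_-(1+O_1(r^{-\epsilon})),\quad g_{22}=\xi_+(1+O_1(r^{-\epsilon})),$$
$$g_{t1}=\xi_-O_1(r^{-1-\epsilon}),\quad g_{t2}=\xi_+O_1(r^{-1-\epsilon}),\quad g_{12}=\rho^2O_1(r^{-2-\epsilon}).$$
The usual expansion [H, HY2] gives this with $\epsilon=1$.

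At a junction with a chart $(\xi_+,\xi_-)$, define
$$\omega_j=\partial_{\xi_-}g(v_j,v_j),\qquad \omega_j'=\partial_{\xi_+}g(v_{j-1},v_{j-1}).$$
Since $\rho^2=\xi_+\xi_-$,
$$\omega_j=\lim_{z\downarrow z_j}2(z-z_j)c_j,\qquad \omega'_j=\lim_{z\uparrow z_j}2(z_j-z)c_{j-1}.\tag{1}$$

**Lemma 2.**

(a) *The form $\rho^2J$ is smooth, and its pull-back to each rod vanishes. The pull-back of $\Theta$ to $I_j$ is $v_j\otimes\beta_j$, where $\beta_j$ is a $\mathfrak k^*$-valued one-form with $\beta_j(v_j)=dz$.*

(b) *At a corner, $\omega_j=\omega_j'>0$. If $\sigma>0$, then $\omega_h<0<\omega_{h+1}$ and $\omega'_{h+1}<0<\omega'_h$.*

*Proof.* (a) We have $\rho^2J=-\operatorname{adj}(g)\,dg$. On $I_j$ the adjugate is a multiple of $v_jv_j^T$, and $v_j^Tdg$ pulls back to zero. The pull-back of $\Theta$ is $-\operatorname{adj}(g)\partial_{\rho^2}g\,dz$, or $-\operatorname{adj}(g)\partial_rg\,dx/(2-2x^2)$ on a degenerate horizon. So its image lies in $\mathbb Rv_j$. Finally, $\operatorname{tr}\Theta=dz$.

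(b) Complete $v_{j-1},v_j$ to a basis with a vector $e$. The coefficient of $\xi_+\xi_-$ in $\det g=-\xi_+\xi_-$ gives $g(e,e)\,\omega_j\omega_j'<0$ at the junction. Axis vectors are spacelike off the axis, so the coefficient $\omega$ or $\omega'$ belonging to an axis vector is positive. At an end of the horizon we may take $e$ rotational, so the other coefficient is negative. At a corner, both limits in (1) equal $\lim 2r_je^{2\nu}$. ∎

## 3. Integration around the orbit space

Fix a real number $k\notin\{z_1,\dots,z_n\}$, and let $R^2=\rho^2+(z-k)^2$. Define connections $d+\mathcal A^\pm$ on $\mathfrak k$-valued functions by
$$\mathcal A^\pm=\tfrac12J\pm K,\qquad K=\frac{(k-z)J+\rho*J}{2R}.$$
The equations $dJ+J\wedge J=0$ and $d(\rho*J)=0$ give
$$K\wedge K=\tfrac14J\wedge J,\qquad dK+\tfrac12(J\wedge K+K\wedge J)=0.$$
Hence both connections are flat.

Let $\psi^+$ be parallel for $\mathcal A^+$ and $\phi^-$ for $\mathcal A^-$. Since $gJ=dg$ and $gK$ is symmetric, $g(\psi^+,\phi^-)$ is constant. We will evaluate this constant at infinity and at the point $(0,k)$.

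We can also write
$$\mathcal A^\pm=\frac{\rho^2J}{2R\,(R\pm(z-k))}\pm\frac{\Theta}{R}.\tag{2}$$
By Lemma 2, $\mathcal A^+$ extends smoothly to the part of the boundary where $z>k$, and $\mathcal A^-$ to the part where $z<k$. On $I_j$, both give the same equation:
$$d\psi+\frac{v_j\,\beta_j(\psi)}{z-k}=0.\tag{3}$$

**Lemma 3.** *As $r\to\infty$, the components of $\psi^+$ and $\phi^-$ have limits*
$$\Big(\psi^t,\ r\psi^1,\ \frac{\xi_+}{2r}\psi^2\Big)\to(T,A,q)\quad\text{in } z\ge0,$$
$$\Big(\phi^t,\ \frac{\xi_-}{2r}\phi^1,\ -r\phi^2\Big)\to(T',-p,A')\quad\text{in } z\le0.$$
*Moreover $g(\psi^+,\phi^-)=-TT'-2Ap-2qA'$.*

*Proof.* Write $g=g_0(1+E)$ with $g_0=\operatorname{diag}(-1,\xi_-,\xi_+)$. Then $J_0=g_0^{-1}dg_0=O(1/\rho)$, and
$$J-J_0=(1+E)^{-1}([J_0,E]+dE).$$
With $L=\operatorname{diag}(1,r,1)$, (W4) gives $L(J-J_0)L^{-1}=O(r^{-\epsilon}/\rho)$.

In $z\ge0$, the coefficients of $J$ and $*J$ in $\mathcal A^+$ are $O(\rho/r)$. They change by $O(\rho/r^2)$ if $k$ is replaced by $0$. For $g=g_0$ and $k=0$, one has $\mathcal A^+=d\log\operatorname{diag}(1,r,\xi_+/r)$.

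So the first triple $\Psi$ satisfies $d\Psi=O(r^{-1-\epsilon})\Psi$. It therefore has a limit independent of direction. The second triple is treated in the same way. Evaluating the pairing along $z=0$, where $\xi_\pm=r$, gives the last formula. ∎

We now solve (3) along the whole boundary, allowing a pole at $z=k$. On $I_j$ the class $\bar\psi$ of $\psi$ modulo $v_j$ is constant. Let $\psi_j$ be the value at the $j$-th junction. Represent the classes on $I_0$ and $I_n$ by
$$\psi_0=T'\partial_t-p\,\eta_1,\qquad \psi_{n+1}=T\partial_t+q\,\eta_2.$$
Define $s=(s_0,\dots,s_n)$ by
$$\psi_{j+1}-\psi_j=s_jv_j.\tag{4}$$
For $j\geq1$ the solution on $I_j$ is
$$\psi=\psi_{j+1}+\frac{v_j}{z-k}\Big((k-z_j)s_j-\int_{z_j}^{z}\beta_j(\psi_{j+1})\Big),\tag{5}$$
where the integral is taken along the edge. There is a mirror formula based at the right end of $I_j$, which covers $j=0$.

Put $\gamma_j=\int_{I_j}\beta_j$. These are the Komar charges of the rods, as in [KL, §4]. For finite rods, $\gamma_j(v_j)=z_{j+1}-z_j$. By Lemma 3, the integrals $\gamma_n(\psi_{n+1})$ and $\gamma_0(\psi_0)$ converge. We obtain, for $1\le j<n$,
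$$(k-z_j)s_j=\gamma_j(\psi_{j+1}),\quad\text{equivalently}\quad (k-z_{j+1})s_j=\gamma_j(\psi_j),\tag{6}$$
and at the two ends,
$$A=(k-z_n)s_n-\gamma_n(\psi_{n+1}),\qquad A'=(z_1-k)s_0+\gamma_0(\psi_0).\tag{7}$$

For any real $k$, a *solution at $k$* will mean a solution of the linear system (4), (6), (7). Its *state* is $s$. Its *right data* and *left data* are
$$\theta=(T,A,q),\qquad \theta'=(T'/2,\,p,\,A').$$

For $k\notin\{z_j\}$, either triple determines the solution. Thus $\theta'=M(k)\theta$ for a rational matrix $M$. The maps $\theta\mapsto\psi_n$, $\psi_{j+1}\mapsto\psi_j$ and $\psi_1\mapsto\theta'$ have determinants
$$-\frac1{k-z_n},\qquad \frac{k-z_{j+1}}{k-z_j},\qquad \frac{k-z_1}{2}.$$
Hence
$$\det M=-\tfrac12.\tag{8}$$

For two solutions, possibly at different parameters, put
$$Q(\psi,\phi)=\theta(\psi)\cdot\theta'(\phi).$$

**Proposition 4.** *Let $k$ be an interior point of a rod $I_j$ of positive length, and let $\psi,\phi$ be solutions at $k$. Write $\operatorname{Res}\psi$ for the residue at $z=k$ of the coefficient of $v_j$. Then*
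$$Q(\psi,\phi)=-\tfrac12\,g|_{(0,k)}(\bar\psi,\bar\phi)+2c_j(k)\operatorname{Res}\psi\operatorname{Res}\phi.\tag{9}$$
*In particular $M$ is symmetric. For $k$ on an axis rod,*
$$M_{11}=\frac1{2N(0,k)^2}\quad(k<-\sigma),\qquad (M^{-1})_{11}=\frac2{N(0,k)^2}\quad(k>\sigma).\tag{10}$$

*Proof.* Extend $\psi|_{z>k}$ and $\phi|_{z<k}$ to parallel sections $\psi^+$ and $\phi^-$. By Lemma 3, $g(\psi^+,\phi^-)=-2Q(\psi,\phi)$.

Choose a basis of $\mathfrak k$ with last vector $v_j$. The last row and column of $g$ are $\rho^2$ times smooth functions of $(\rho^2,z)$. So near $(0,k)$, in block form,
$$J=\begin{pmatrix}O(1)&O(\rho^2)\\O(1/\rho)&2\,d\rho/\rho+O(1)\end{pmatrix}.$$
In $z\ge k$, the coefficients of $J$ and $*J$ in $\mathcal A^+$ are at most $\rho/R$. The term $2\,d\rho/\rho$ contributes $d\log(R+z-k)$.

Write $\psi^+=(u,f)$. It follows that $(u,\tfrac12(R+z-k)f)$ satisfies a linear system with bounded coefficients in $z\ge k$. It therefore has a limit at $(0,k)$. Restricting to the boundary identifies the limit as $(\bar\psi,\operatorname{Res}\psi)$.

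Similarly, if $\phi^-=(\tilde u,\tilde f)$, then $(\tilde u,-\tfrac12(R-z+k)\tilde f)$ tends to $(\bar\phi,\operatorname{Res}\phi)$ in $z\le k$. Letting $\rho\to0$ along $z=k$ proves (9).

On the solution space, $Q$ has matrix $M$ in right data and $M^{-1}$ in left data. On a right axis rod $T=dt(\bar\psi)$, so (9) gives
$$(M^{-1})_{11}=Q^{-1}(T,T)=-2g^{tt}.$$
On a left axis rod $T'=dt(\bar\psi)$, so $M_{11}=Q^{-1}(T'/2,T'/2)=-g^{tt}/2$. ∎

## 4. A Lorentzian inner product on the states

Let $V=\mathbb R^{n+1}$, with standard basis $\delta_0,\dots,\delta_n$. Define linear functionals $\tau,p,q$ on $V$ by
$$\sum_js_jv_j=\tau(s)\,\partial_t+p(s)\,\eta_1+q(s)\,\eta_2 .$$
Thus $\tau(s)=s_h$. On the state of a solution, $p$ and $q$ have their earlier meanings, and $\tau=T-T'$.

Use coordinates $s_1,\dots,s_n$ on $\ker q$, and $s_0,\dots,s_{n-1}$ on $\ker p$. Define operators $Z$ on $\ker q$ and $Z'$ on $\ker p$ by
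$$(Zs)_j=z_js_j-\sum_{i>j}\gamma_j(v_i)s_i,\qquad (Z's)_j=z_{j+1}s_j+\sum_{i<j}\gamma_j(v_i)s_i.$$
Both are triangular, with eigenvalues $z_1,\dots,z_n$. Equations (6) and (7) say that
$$s=q\,\delta_0+(k-Z)^{-1}B\theta=p\,\delta_n+(k-Z')^{-1}B'\theta'\tag{11}$$
for constant maps $B,B'$. Here $(B(1,0,0))_j=\gamma_j(\partial_t)$. Substituting (11) into the opposite data gives constant matrices $C,C',D,D'$ with
$$\begin{aligned}M(k)&=-k\operatorname{diag}(0,0,1)+D+C(k-Z)^{-1}B,\\ M(k)^{-1}&=k\operatorname{diag}(0,1,0)+D'-C'(k-Z')^{-1}B'.\end{aligned}\tag{12}$$
Since $T-T'=\tau(s)$, the first rows of $C$ and $C'$ are $-\tau/2$ and $-\tau$. For the same reason, $D_{11}=\frac12$ and $D'_{11}=2$.

**Lemma 5.**

(a) *Let $z_j$ be a simple eigenvalue. For fixed $\theta$ put $b_j=\lim_{k\to z_j}(k-z_j)s_j$. For fixed $\theta'$ put $b'_j=\lim_{k\to z_j}(k-z_j)s_{j-1}$. Then*
$$\operatorname{Res}_{z_j}\theta\cdot M\theta=\omega_jb_j^2,\qquad \operatorname{Res}_{z_j}\theta'\cdot M^{-1}\theta'=-\omega'_j(b_j')^2.$$

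(b) *If $\sigma=0$, the coefficient of $k^{-2}$ in the expansion of $\theta\cdot M\theta$ at $0$ is positive for some $\theta$. The same holds for $M^{-1}$. Moreover $\gamma_h(v_{h\pm1})\ne0$.*

(c) *The vectors $Z^aB\theta$, $a\ge0$, span $\ker q$. The vectors $(Z')^aB'\theta'$ span $\ker p$.*

*Proof.* We treat right data. For left data, use the mirror argument with $k$ approaching from the left.

(a) Let $k\downarrow z_j$. The vector $\psi_{j+1}$ stays bounded, and $\operatorname{Res}\psi\to b_j$ by (5). Apply (9) and (1).

(b) On $I_{h+1}$, the form induced by $g$ on $\mathfrak k/v_{h+1}$ has determinant $O(z^2)$, by (W3). Since $\det g=-\rho^2$, we get $c_{h+1}(k)\ge c/k^2$ for some $c>0$ and all small $k>0$.

As $k\downarrow0$, $\operatorname{Res}\psi$ tends to $\lim ks_{h+1}$, which is a nonzero functional of $\theta$. Indeed, if $h+1=n$, it equals $A+\gamma_n(\psi_{n+1})$. Otherwise it equals $\gamma_{h+1}(\psi_{h+2})$, where $\gamma_{h+1}\neq0$ and $\theta\mapsto\psi_{h+2}$ is invertible at $k=0$.

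The pole of $M$ has order at most two, so (9) gives the first claim. Hence $Z$ has a nontrivial Jordan block at $0$. This requires $\gamma_h(v_{h+1})\neq0$.

(c) If the vectors do not span, a left eigenvector of $Z$ annihilates the range of $B$. The solution space at that eigenvalue then has dimension greater than three.

But if $z_j$ is simple, (6) shows that a solution at $z_j$ is determined by $\psi_j$. If $\sigma=0$, a solution at $0$ is determined by $(\psi_h,s_h)$, subject to $\gamma_h(\psi_h)=0$. This condition is nontrivial by (b). In both cases the dimension is at most three. ∎

If $z_j$ is simple, let $E_j$ and $E_j'$ be the eigenvectors of $Z$ and $Z'$ for $z_j$, normalized by
$$E_j\in\delta_j+\operatorname{span}(\delta_i:i<j),\qquad E'_j\in\delta_{j-1}+\operatorname{span}(\delta_i:i\ge j).\tag{13}$$
They are the states of solutions at $z_j$ with zero right data and zero left data, respectively. We use the same symbols for these solutions.

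Let $\mathcal H\subset\ker q$ and $\mathcal H'\subset\ker p$ be the invariant planes belonging to the eigenvalues $z_h,z_{h+1}$.

**Proposition 6.** *There is an inner product of signature $(n,1)$ on $V$ with the following properties.*

(a) *$\langle\delta_0,\cdot\rangle=q$ and $\langle\delta_n,\cdot\rangle=p$. The operators $Z$ and $Z'$ are self-adjoint.*

(b) *If $\psi$ and $\phi$ are solutions at $k,l\notin\{z_j\}$, then*
$$Q(\psi,\phi)-Q(\phi,\psi)=(k-l)\langle s(\psi),s(\phi)\rangle.\tag{14}$$
*The identity also holds for the solutions $E_j,E_j'$.*

(c) *$\langle E_j,E_j\rangle=\omega_j$ and $\langle E'_j,E'_j\rangle=\omega'_j$.*

(d) *For $|c|\le\sigma$, the form $\langle y,(Z-c)y\rangle$ is nonnegative on $\mathcal H$, and $\langle y,(Z'-c)y\rangle$ is nonpositive on $\mathcal H'$.*

*Proof.* We use the classical symmetric realization of a symmetric rational matrix [YT]. Since $M$ is symmetric, its expansion at infinity shows that every $CZ^aB$ is symmetric. On $\ker q$ define
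$$\langle Z^aB\theta,Z^bB\tilde\theta\rangle=\theta\cdot CZ^{a+b}B\tilde\theta.$$
This respects linear relations in the second argument, and by symmetry also in the first. By Lemma 5(c), it defines a symmetric form on $\ker q$. The operator $Z$ is self-adjoint for it, and $\langle B\theta,y\rangle=\theta\cdot Cy$.

Extend the form to $V$ by making $\delta_0$ a unit vector orthogonal to $\ker q$. The left side of (14) equals $\theta(\psi)\cdot(M(l)-M(k))\theta(\phi)$. So (14) follows from (11), (12) and the resolvent identity.

The same construction with $Z',B',C',\delta_n$ gives a second form satisfying (14). States span $V$ by (11) and Lemma 5(c), so the two forms agree. This proves (a).

For fixed $\theta$, the residue of the solution at a simple $z_j$ is $b_jE_j$. By Lemma 5(c), $b_j\ne0$ for some $\theta$. The analogous statement holds for $E'_j$. Taking residues in (14) completes (b).

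By (12), the residue of $\theta\cdot M\theta$ at $z_j$ is $b_j^2\langle E_j,E_j\rangle$. Comparison with Lemma 5(a) gives the first formula in (c). The second follows in the same way.

If $\sigma>0$, then (c) and Lemma 2(b) show that $\mathcal H$ and $\mathcal H'$ are Lorentzian planes and that (d) holds.

If $\sigma=0$, then $Z^2=0$ on $\mathcal H$, and Lemma 5(b) gives $y\in\mathcal H$ with $\langle y,Zy\rangle>0$. Since $\langle Zy,Zy\rangle=0$, the plane $\mathcal H$ is Lorentzian. In the basis $y,Zy$, the form $\langle\cdot,Z\cdot\rangle$ is $\operatorname{diag}(\langle y,Zy\rangle,0)$. The same argument applies to $\mathcal H'$, with the opposite sign coming from (12).

Finally, $V$ is the orthogonal sum of $\mathbb R\delta_0$, $\mathcal H$, and the positive lines $\mathbb RE_j$ of the corners. So its signature is $(n,1)$. ∎

Define $m\in V$ by $\langle m,\cdot\rangle=\tau$. It is orthogonal to $\delta_j$ for every $j\ne h$. The first rows of $C,C'$ give $B(1,0,0)=-m/2$ and $B'(1,0,0)=-m$. So (10) and (12) become
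$$N(0,k)^{-2}=\begin{cases}1+\frac12\langle m,(k-Z)^{-1}m\rangle,&k<-\sigma,\\[2pt] 1-\frac12\langle m,(k-Z')^{-1}m\rangle,&k>\sigma.\end{cases}\tag{15}$$

If $p(y)=q(y)=0$ and $1\le j<n$, the definitions give $(Zy-Z'y)_j=-\tau(y)\gamma_j(\partial_t)$. Therefore
$$\langle\tilde y,Zy\rangle-\langle\tilde y,Z'y\rangle=\tfrac12\tau(\tilde y)\tau(y)\qquad\text{for } y,\tilde y\in\ker p\cap\ker q.\tag{16}$$

## 5. The lapse

At a corner, put
$$e_j=E_j/\sqrt{\omega_j},\qquad e'_j=E'_j/\sqrt{\omega_j},\qquad N_j=N(0,z_j).$$
Both vectors have unit length, because $\omega_j=\omega'_j$. By (13), $\tau(e_j)=0$ at a left corner and $\tau(e'_j)=0$ at a right corner.

**Lemma 7.** *The vector $m$ is timelike. On each side of the horizon, $N(0,z)$ is strictly increasing in $|z|$.*

*Proof.* Regard $(\rho,z)$ as cylindrical coordinates on $\mathbb R^3$, so that $\operatorname{div}J=0$. Let $U=g^{-1}dt$ and $\varphi=g(U,U)=-N^{-2}$. Then
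$$\nabla\varphi=g(U,\nabla U),\qquad \Delta\varphi=g(\nabla U,\nabla U).$$
Since $U^\perp$ is spacelike, $\Delta\varphi-|\nabla\varphi|^2/\varphi\ge0$. This says that $\log N$ is subharmonic off the axis.

It is bounded above, so it extends subharmonically across the axis, which is a polar set. It is nonconstant and tends to $0$ at infinity. The maximum principle gives $\log N\le-c/r$ for large $r$, with $c>0$. Letting $k\to\infty$ in (15), we get $\langle m,m\rangle<0$.

Write $m=m_{\mathcal H'}+\sum_{j<h}\tau(e'_j)e'_j$ with $m_{\mathcal H'}\in\mathcal H'$. Since $(Z')^2=\sigma^2$ on $\mathcal H'$, (15) gives, for $k>\sigma$,
$$2(N^{-2}-1)=\frac{-\langle m,m\rangle}{k-\sigma}+\frac{-\langle m_{\mathcal H'},(Z'-\sigma)m_{\mathcal H'}\rangle}{k^2-\sigma^2}+\sum_{j<h}\frac{\tau(e'_j)^2(\sigma-z_j)}{(k-\sigma)(k-z_j)}.$$
The first numerator is positive and the others are nonnegative. So the right side is strictly decreasing in $k$. The left axis is treated in the same way, using $Z$. ∎

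**Lemma 8.** *There are numbers $\lambda_j=\pm N_j$ such that*
$$\big(q(e'_j),A(e'_j)\big)=\lambda_j\big(p(e_j),-A'(e_j)\big)\quad\text{at a right corner},$$
$$\big(p(e_j),A'(e_j)\big)=\lambda_j\big(q(e'_j),-A(e'_j)\big)\quad\text{at a left corner}.$$

*Proof.* Put $W=M^{-1}$. By (12) and the construction of the inner product,
$$\operatorname{Res}_{z_j}M=\theta'(e_j)^{\otimes2},\qquad \operatorname{Res}_{z_j}W=-\theta(e'_j)^{\otimes2}.$$
Let a hat denote the lower right $2\times2$ block. The Schur complement formula and (8) give
$$W_{11}\widehat W-(W_{12},W_{13})^{\otimes2}=-2\operatorname{adj}\widehat M.$$

At a right corner, $T(e'_j)=\tau(e'_j)=0$. So the first row of $W$ is regular at $z_j$, and $W_{11}(z_j)=2/N_j^2$ by (10). Taking residues gives
$$\big(A(e'_j),q(e'_j)\big)^{\otimes2}=N_j^2\big(-A'(e_j),p(e_j)\big)^{\otimes2}.$$
This is the first claim.

At a left corner the first row of $M$ is regular, and $M_{11}(z_j)=1/(2N_j^2)$. The second claim follows by taking residues in
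$$M_{11}\widehat M-(M_{12},M_{13})^{\otimes2}=-\tfrac12\operatorname{adj}\widehat W.\qquad∎$$

## 6. The determinant inequality

**Theorem 9.** *Let $0\le a<h<b\le n$, and suppose the set of corners*
$$S=\{1,\dots,a\}\cup\{b+1,\dots,n\}$$
*is nonempty. Suppose also that $N_i\ge N_j$ whenever $i\in S$ and $j$ is a corner outside $S$. Then*
$$|\det(v_a,v_b)|<1 .$$

*Proof.* Let $Y=\{\delta_0,\delta_n,m\}^\perp$. It is positive definite, by Proposition 6 and Lemma 7. Let $P$ be the orthogonal projection onto $Y$. For each corner set
$$(u_j,w_j)=\begin{cases}(e_j,e'_j),&j\text{ left},\\(e'_j,e_j),&j\text{ right},\end{cases}\qquad x_j=Pu_j,\qquad X_{ij}=\langle w_i,x_j\rangle.$$
By (13), the vectors $\delta_0,\delta_n$ and the $u_j$ form a basis of $m^\perp$. So the $x_j$ form a basis of $Y$. Explicitly,
$$x_j=e_j-p(e_j)\delta_n\quad(j\text{ left}),\qquad x_j=e'_j-q(e'_j)\delta_0\quad(j\text{ right}).\tag{17}$$

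**Step 1: the matrix $\lambda_iX_{ij}$ is symmetric.** Let $i\neq j$ be corners on the same side. Then $\tau(e'_j)\tau(e_i)=0$, so (14) gives
$$(z_j-z_i)\langle e'_j,e_i\rangle=A(e'_j)p(e_i)+q(e'_j)A'(e_i).$$
If both are right corners, then $X_{ij}=\langle e_i,e'_j\rangle$. Lemma 8 gives
$$\lambda_iX_{ij}=\lambda_i\lambda_j\,\frac{p(e_j)A'(e_i)-p(e_i)A'(e_j)}{z_j-z_i}.$$
If both are left corners, then $X_{ij}=\langle e'_i,e_j\rangle$, and
$$\lambda_iX_{ij}=\lambda_i\lambda_j\,\frac{A(e'_i)q(e'_j)-A(e'_j)q(e'_i)}{z_i-z_j}.$$
Both expressions are symmetric. If $i$ is right and $j$ is left, (17) and Lemma 8 give
$$\lambda_iX_{ij}=-\lambda_i\,p(e_i)p(e_j)=-q(e'_i)p(e_j)=-\lambda_j\,q(e'_i)q(e'_j)=\lambda_jX_{ji}.$$
Hence the operator $\Sigma$ on $Y$ defined by $\Sigma x_j=\lambda_jPw_j$ is self-adjoint.

**Step 2: the eigenvalues of $\Sigma$.** For $y\in Y$, (16) gives $\langle y,Zy\rangle=\langle y,Z'y\rangle$. Expand each side in the invariant subspaces of its operator. Proposition 6(d), with $c=0$, yields
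$$\sum_{\text{corners}}z_j\langle y,e_j\rangle^2\le\sum_{\text{corners}}z_j\langle y,e'_j\rangle^2.$$
Left corners have $z_j<0$, and right corners have $z_j>0$. So this is the inequality $\sum|z_j|\langle y,w_j\rangle^2\le\sum|z_j|\langle y,u_j\rangle^2$. By Step 1 it becomes
$$\sum_j|z_j|\,N_j^{-2}\langle\Sigma y,x_j\rangle^2\le\sum_j|z_j|\langle y,x_j\rangle^2.$$

In the coordinates $|z_j|^{1/2}\langle y,x_j\rangle$ on $Y$, the matrix of $\Sigma$ is therefore $\operatorname{diag}(N_j)$ times a contraction. Put $d=|S|$. As in Weyl's inequality [W], it follows that the spectral radius of $\Lambda^d\Sigma$ is at most the product of the $d$ largest $N_j$. By hypothesis, that product is $\prod_{j\in S}N_j$.

The operator $\Lambda^d\Sigma$ is self-adjoint for the Euclidean inner product induced from $Y$. Its norm thus equals its spectral radius. With $x_S=\bigwedge_{j\in S}x_j$, we obtain
$$|\det X_{SS}|\prod_{j\in S}N_j=|\langle\Lambda^d\Sigma\,x_S,x_S\rangle|\le|x_S|^2\prod_{j\in S}N_j .$$

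By (17), every $|x_j|\le1$. The set $S$ contains $1$ or $n$. If $n\in S$, then $q(E'_n)=q(\delta_{n-1})\ne0$, because $v_{n-1}$ is not parallel to $v_n$. Hence $|x_n|<1$. Likewise $|x_1|<1$ if $1\in S$. Hadamard's inequality now gives
$$|\det X_{SS}|\le|x_S|^2<1.$$

**Step 3: $\det X_{SS}=\pm\det(v_a,v_b)$.** Consider three lists of $d+2$ vectors:
$$\mathcal U=(\delta_n,\delta_0,(u_j)_{j\in S}),\qquad \mathcal W=(\delta_n,\delta_0,(w_j)_{j\in S}),$$
$$\mathcal D=(\delta_0,\dots,\delta_a,\delta_b,\dots,\delta_n).$$
Write $\langle\mathcal W,\mathcal U\rangle$ for the matrix of inner products. By (17), $\det X_{SS}=\det\langle\mathcal W,\mathcal U\rangle$. By (13), $\mathcal U$ is obtained from $\mathcal D$ by a matrix of determinant $\pm\prod_S\omega_j^{-1/2}$.

Since $Z$ and $Z'$ are triangular and self-adjoint,
$$\langle e_j,\delta_i\rangle=0\ \ (i<j),\qquad \langle e_j,\delta_j\rangle=\sqrt{\omega_j},$$
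$$\langle e'_j,\delta_i\rangle=0\ \ (i\ge j),\qquad \langle e'_j,\delta_{j-1}\rangle=\sqrt{\omega_j}.$$
So each $w_j$ with $j\in S$ is orthogonal to $\delta_a$ and $\delta_b$. These $w_j$ pair with the remaining members of $\mathcal D$ in two triangular blocks, with diagonal entries $\sqrt{\omega_j}$.

The pairings of $\delta_n,\delta_0$ with $\delta_a,\delta_b$ are the components of $v_a,v_b$. Thus
$$\det\langle\mathcal W,\mathcal D\rangle=\pm\det(v_a,v_b)\prod_{j\in S}\omega_j^{1/2}.$$
The factors $\omega_j$ cancel. Together with Step 2, this proves the theorem. ∎

## 7. Proof of Theorem 1

### The rod structure

List the corners in order of decreasing lapse, breaking ties arbitrarily. By Lemma 7, every nonempty initial segment of this list is a set $S$ as in Theorem 9. The vectors $v_a,v_b$ are integral, so Theorem 9 forces $v_a\parallel v_b$.

Suppose there are at least two corners. The initial segment of length one gives a pair $(a,b)$. The segment of length two gives $(a+1,b)$ or $(a,b-1)$. In the first case $v_a\parallel v_b\parallel v_{a+1}$. In the second, $v_b\parallel v_a\parallel v_{b-1}$. Either way, two adjacent axis rods have parallel vectors, contradicting (W2).

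So there is at most one corner. With none, the rods are $\eta_2,H,\eta_1$. With one, we may interchange the rotation planes to make it a right corner. Then $n=3$ and $v_2\parallel v_0$, so the rods are $\eta_2,H,\pm\eta_2,\eta_1$.

### The metric: non-degenerate horizon

Lucietti and Tomlinson [LT1], using the uniqueness theorem of [HY1], proved that the non-degenerate solutions without conical singularities having these two rod structures are the Myers–Perry black holes and the Pomeransky–Sen'kov rings. This completes the proof when $\sigma>0$.

### The metric: degenerate horizon

By [FL, Theorem 2], there is at most one degenerate solution with given rod vectors, rod lengths and angular momenta $J_1,J_2$. It suffices to match these data with a known solution. In units $G=1$, the Komar integrals over the horizon give $|J_i|=\frac\pi2|\gamma_h(\eta_i)|$. The signs of the $J_i$ can be changed by reversing the angles.

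If there is no corner, Lemma 5(b) gives $J_1J_2\neq0$. Every such pair is realized by an extremal Myers–Perry black hole.

Now take the ring structure, with $h=1$, $v_2=\eta_2$ and $z_3=\ell$. Extremal Pomeransky–Sen'kov rings realize every pair with $|J_1|>3|J_2|>0$ [R, §2]. We show that any solution satisfies this inequality, and that $J_1,J_2$ determine $\ell$.

Put $\mu=-\langle m,m\rangle$ and $\hat m=\pm m/\sqrt\mu$. Let $y$ be a unit vector spanning $Y=\mathbb R(\delta_2-\delta_0)$. Here $E'_3=\delta_2$. So, for a suitable sign of $y$,
$$e'_3=\cos\alpha\,\delta_0+\sin\alpha\,y,\qquad \cos\alpha=\omega_3^{-1/2},\quad 0<\alpha<\tfrac\pi2.$$
For a suitable sign of $\hat m$, the inner products of $e_3$ with $(\delta_3,y,\hat m)$ are $(\sec\alpha,0,\tan\alpha)$.

By the proof of Proposition 6, the quadratic forms of $Z$ and $Z'$ are
$$\ell\langle e_3,\cdot\rangle^2+\langle f,\cdot\rangle^2\qquad\text{and}\qquad \ell\langle e'_3,\cdot\rangle^2-\langle f',\cdot\rangle^2,$$
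where $f\in\mathcal H$ and $f'\in\mathcal H'$ are nonzero null vectors. Since $f\perp e_3$, its inner products with $(\delta_3,y,\hat m)$ are $c(\sin\alpha,\pm\cos\alpha,1)$. Since $f'\perp e'_3$, its inner products with $(\delta_0,y,\hat m)$ are $c'(\sin\alpha,-\cos\alpha,\pm1)$.

Apply (16) to the pairs $(y,\hat m)$, $(y,y)$ and $(\hat m,\hat m)$ in turn. This gives
$$c^2=(c')^2,\qquad \ell=2c^2\cot^2\alpha,\qquad \mu=8c^2.$$
Also $\gamma_1(\eta_1)=-\langle m,Z\delta_3\rangle$ and $\gamma_1(\eta_2)=\langle m,Z'\delta_0\rangle$. Therefore
$$|J_1|=\frac\pi2\sqrt\mu\,c^2\Big(\sin\alpha+\frac2{\sin\alpha}\Big),\qquad |J_2|=\frac\pi2\sqrt\mu\,c^2\sin\alpha.$$
Hence $|J_1/J_2|=1+2/\sin^2\alpha>3$. The two angular momenta determine $\alpha$ and $c^2$, and so determine $\ell$.

The extremal Pomeransky–Sen'kov ring with the same angular momenta obeys the same formulas, so it has the same $\ell$. By [FL], the two solutions are isometric. ∎

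*Remark.* By (15), the ADM mass is $3\pi\mu/8$. The last formulas then give $M_{\rm ADM}^3=\frac{27\pi}{4}|J_2|(|J_1|-|J_2|)$. This is the mass formula obtained from the explicit extremal ring in [R], and it provides an independent check on our signs and constants.

## References

[ADN] L. Andersson, M. Dahl, G. Nilsson, *On the Geroch conjecture for toric gravitational instantons*, arXiv:2610.41875.

[BKN] *On the toric Bando–Kasue–Nakajima conjecture*, arXiv:2611.21430.

[BZ] V. Belinski, V. Zakharov, *Stationary gravitational solitons with axial symmetry*, Sov. Phys. JETP 50 (1979) 1.

[C] P. Chruściel, *On higher dimensional black holes with abelian isometry group*, J. Math. Phys. 50 (2009) 052501.

[CT] Y. Chen, E. Teo, *A rotating black lens solution in five dimensions*, arXiv:0808.0587.

[EF] H. Elvang, P. Figueras, *Black Saturn*, JHEP 05 (2007) 050.

[ER] R. Emparan, H. Reall, *A rotating black ring solution in five dimensions*, Phys. Rev. Lett. 88 (2002) 101101.

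[FL] P. Figueras, J. Lucietti, *On the uniqueness of extremal vacuum black holes*, arXiv:0906.5565.

[GIS] G. Gibbons, D. Ida, T. Shiromizu, *Uniqueness and non-uniqueness of static vacuum black holes in higher dimensions*, Prog. Theor. Phys. Suppl. 148 (2002) 284.

[H] T. Harmark, *Stationary and axisymmetric solutions of higher-dimensional general relativity*, Phys. Rev. D 70 (2004) 124002.

[HKWX] Q. Han, M. Khuri, G. Weinstein, J. Xiong, *Kerr black hole uniqueness*, arXiv:2608.23325.

[HY1] S. Hollands, S. Yazadjiev, *Uniqueness theorem for 5-dimensional black holes with two axial Killing fields*, arXiv:0707.2775.

[HY2] S. Hollands, S. Yazadjiev, *A uniqueness theorem for stationary Kaluza–Klein black holes*, arXiv:0812.3036.

[KL] H. Kunduri, J. Lucietti, *Existence and uniqueness of asymptotically flat toric gravitational instantons*, Lett. Math. Phys. 111 (2021) 133, arXiv:2107.02540.

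[KWY] M. Khuri, G. Weinstein, S. Yamada, *Stationary vacuum black holes in 5 dimensions*, arXiv:1711.05229.

[LT1] J. Lucietti, F. Tomlinson, *Moduli space of stationary vacuum black holes from integrability*, arXiv:2008.12761.

[LT2] J. Lucietti, F. Tomlinson, *On the nonexistence of a vacuum black lens*, arXiv:2012.00381.

[MI] Y. Morisawa, D. Ida, *A boundary value problem for the five-dimensional stationary rotating black holes*, Phys. Rev. D 69 (2004) 124005.

[Mon] *Monodromy matrices from rod data of five-dimensional vacuum black holes*, arXiv:2612.14969.

[MP] R. Myers, M. Perry, *Black holes in higher dimensional space-times*, Ann. Phys. 172 (1986) 304.

[MTY] Y. Morisawa, S. Tomizawa, Y. Yasui, *Boundary value problem for black rings*, Phys. Rev. D 77 (2008) 064019.

[NM] G. Neugebauer, R. Meinel, *Progress in relativistic gravitational theory using the inverse scattering method*, J. Math. Phys. 44 (2003) 3407.

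[PS] A. Pomeransky, R. Sen'kov, *Black ring with two angular momenta*, arXiv:hep-th/0612005.

[R] H. Reall, *Counting the microstates of a vacuum black ring*, arXiv:0712.3226.

[W] H. Weyl, *Inequalities between the two kinds of eigenvalues of a linear transformation*, Proc. Natl. Acad. Sci. USA 35 (1949) 408.

[YT] D. Youla, P. Tissi, *N-port synthesis via reactance extraction, Part I*, IEEE Int. Conv. Rec. 14 (1966) 183.
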